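\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notations}[equation]{Notations}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathfrak M}
\newcommand{\tc}{\mathsf c}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
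\newcommand{\Ss}{\operatorname{SS}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\CCs}{\operatorname{CC}^{\mathrm{st}}}

\title{Quivers with loops and singular supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bozec showed that the irreducible components of the seminilpotent variety of a quiver with loops form the crystal $\mathcal B(\infty)$. We prove that they classify all the simple equivariant perverse sheaves with seminilpotent singular support, with a unitriangular matrix of characteristic cycles, and that all these sheaves are Lusztig sheaves. This holds for every quiver, with loops and oriented cycles allowed, and for each of the four notions of seminilpotency, which settles a conjecture of Hennecart. We also show that a component is determined by the dimension vectors of one canonical flag, and we give the corresponding classification for Nakajima quiver varieties.
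\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Lusztig attached in~\cite{Lu1} two geometric objects to a quiver without loops: a set of simple perverse sheaves, which gives the canonical basis of the quantum group, and a Lagrangian variety, which contains their singular supports. The irreducible components of this variety form the crystal $\mathcal B(\infty)$ by~\cite{KSa}, and they index the semicanonical basis of~\cite{Lu2}. Lusztig conjectured that the condition on the singular support characterizes his sheaves.

For quivers with loops, the canonical basis was constructed by Bozec in~\cite{Bo1}. In~\cite{Bo2} he introduced the \emph{seminilpotent} variety, proved that it is Lagrangian, and identified its set of components with a generalized crystal $\mathcal B(\infty)$. Hence there are as many components as Lusztig sheaves, and this equality yields the semicanonical basis. In the presence of oriented cycles one has to distinguish arbitrary flags from flags whose steps are each concentrated at one vertex, see~\cite{BSV}. Exchanging the arrows and their opposites, one gets four varieties and four families of Lusztig sheaves.

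Hennecart conjectured in~\cite{He1} that each of the four families is characterized by its singular supports. He proved this for affine quivers and for quivers with one vertex. He also pointed out that, for arbitrary flags, no bijection between Lusztig sheaves and components was known. For the second kind of flags he proved in~\cite{He2} that the characteristic cycles of the Lusztig sheaves form a basis of the lattice spanned by the components; this does not exclude the existence of other simple sheaves. For quivers without loops, Lusztig's original conjecture is the main result of the preprint~\cite{FLX} of Fang, Lan and Xiao, and characteristic cycles on Nakajima varieties are studied in~\cite{FL}. Earlier, Webster~\cite{We} had deduced Lusztig's conjecture from an unpublished injectivity theorem of Baranovsky and Ginzburg, which \textit{a priori} does not cover loops (see~\cite[\S1]{He1}). Our proofs use none of these results.

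We prove here Hennecart's conjecture for all quivers. In fact, Theorem~\ref{thmA} applies to a family of varieties depending on integer weights on the arrows, which contains the four seminilpotent ones. For these four, Theorem~\ref{thmB} strengthens the results of~\cite{Bo2} in two ways. The parametrization of the components by compositions, found there for one vertex, is extended to every quiver. The equality of cardinalities becomes a canonical bijection between the components and \emph{all} the simple equivariant perverse sheaves with singular support in the variety. This bijection is unitriangular for characteristic cycles and respects the subsets $\mathcal B(\lambda)$.

These theorems are stated in the first section. In the second one we construct one simple sheaf for each component of a Lagrangian subvariety of a Nakajima variety. We use $\C^*$-actions as in Nakajima's~\cite[5.8]{Na}, together with the Kirwan surjectivity theorem of McGerty and Nevins~\cite{MN}. The varieties and sheaves involved are versions of Webster's relative precores and of the sheaves he constructs on them~\cite{We}. In the third section we bound the number of simple sheaves by the dimension of a space of traces. Bounding simple modules by Poisson traces, and comparing these with the cohomology of a smoothing, are ideas of Etingof and Schedler~\cite{ES1,ES2}. The passage to highest weight spaces comes from the theory of category $\mathcal O$, see~\cite{BLPW}. The two counts agree, and the last section draws the consequences.

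\section{Lusztig quiver varieties}

Let $Q=(I,\Omega)$ be any finite quiver and $(I,H=\Omega\sqcup\bar\Omega)$ its double, with $\epsilon=1$ on $\Omega$ and $\epsilon=-1$ on $\bar\Omega$. Fix an $I$-graded complex vector space $V$ of dimension $\nu\in\N^I$, with a homogeneous basis. Put $G=\prod_iGL(V_i)$, $\mathfrak g=\operatorname{Lie}G$ and:
\[
E=\bigoplus_{h\in\Omega}\Hom(V_{s(h)},V_{t(h)}),\qquad
\bar E=\bigoplus_{h\in H}\Hom(V_{s(h)},V_{t(h)}).
\]
The trace identifies $\bar E$ with $T^*E$, and the moment map is $\mu(x)=\sum_h\epsilon(h)x_{\bar h}x_h$. If $p$ is a path of the double, possibly trivial, $x_p$ is the corresponding endomorphism of $V$.

Perverse sheaves are algebraically constructible, with complex coefficients, and simple ones are counted up to isomorphism. The characteristic cycle $\CC(\F)$ of a perverse sheaf is an effective Lagrangian cycle whose support is the singular support $\Ss(\F)$.

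\begin{definition}
A \emph{weighting} is a map $m:H\to\Z$ such that $m_h+m_{\bar h}=1$ for all $h$. We extend it additively to paths. A \emph{type} is a family $\tc=(\tc_k)_{k\in\Z}$ of elements of $\N^I$ with sum $\nu$. We write $\tc\preceq\tc'$ if $\sum_{k\le a}\tc_k\le\sum_{k\le a}\tc'_k$ in $\N^I$ for every $a$.
\end{definition}

For each type, choose a decomposition $V=\bigoplus_kV^k$ into coordinate subspaces with $\dim V^k=\tc_k$. Let $P_\tc\subseteq G$ be the stabilizer of the flag $(V^{\le k})_k$. Given a weighting $m$, set:
\[
\bar E_\tc=\{x\in\bar E\mid x_h(V^{\le k})\subseteq V^{\le k-m_h}\text{ for all }h,k\},\qquad E_\tc=E\cap\bar E_\tc .
\]
Let $L_\tc$ be the direct image of the constant sheaf under the proper map $G\times^{P_\tc}E_\tc\to E$. By the decomposition theorem, it is a sum of shifts of simple equivariant perverse sheaves.

\begin{definition}
We denote by $\mathcal P^m(\nu)$ the set of simple perverse sheaves occurring in some $L_\tc$, and call them \emph{Lusztig sheaves}. We put:
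\[
\Lambda^m(\nu)=\bigcup_\tc G\cdot\big(\bar E_\tc\cap\mu^{-1}(0)\big).
\]
\end{definition}

Each term of this union is closed and only finitely many are distinct, so $\Lambda^m(\nu)$ is closed. The following will be proved in section~\ref{secproofs}:

\begin{theorem}\label{thmA}
For any quiver and any weighting $m$, a simple $G$-equivariant perverse sheaf $\F$ on $E$ satisfies $\Ss(\F)\subseteq\Lambda^m(\nu)$ if and only if $\F\in\mathcal P^m(\nu)$. The characteristic cycles of these sheaves are linearly independent.
\end{theorem}

\subsection{The seminilpotent case}

Assume that $m$ takes its values in $\{0,1\}$. Then $\Lambda^m(\nu)$ consists of the $x\in\mu^{-1}(0)$ which preserve some $I$-graded flag, in such a way that the arrows of weight $1$ \emph{lower} it, that is, act by zero on the associated graded space. When $m$ is the indicator function of $\Omega$, this is the definition of seminilpotency in~\cite{Bo2}.

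Call a flag \emph{restricted} if each of its subquotients is concentrated at one vertex. Call $m$ \emph{restricted} if there is a total order on $I$ such that, for every $h$ which is not a loop, $m_h=1$ if and only if $s(h)<t(h)$.

\begin{lemma}\label{restricted}
Let $m$ be restricted. Up to conjugation, the pairs $(P_\tc,\bar E_\tc)$ are exactly those formed by the stabilizer of a restricted flag and the space of all $x$ such that the loops of weight $0$ preserve this flag and all the other arrows lower it.
\end{lemma}

\begin{proof}
Refine $(V^{\le k})_k$ by the subspaces $V^{\le k-1}\oplus\bigoplus_{j\le i}V^k_j$, for $i\in I$. The new flag is restricted. It induces the same flag on each $V_i$, so the stabilizer and the conditions on the loops are unchanged. Consider $h:i\to j$ with $i\neq j$. Then $x_h$ preserves the new flag if and only if, for all $k$, it maps $V_i^{\le k}$ to $V_j^{\le k}$ when $j<i$, and to $V_j^{\le k-1}$ when $j>i$. This is the condition defining $\bar E_\tc$. Such an arrow lowers any restricted flag that it preserves. Finally, a restricted flag is its own refinement.
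\end{proof}

Hence the four cases of the conjecture of~\cite{He1} are contained in~\ref{thmA}. For arbitrary flags, take for $m$ the indicator function of $\Omega$ or of $\bar\Omega$. For restricted flags, take a restricted weighting which agrees with one of these two functions on the loops.

\begin{notations}
For $x\in\Lambda^m(\nu)$ and $a\in\Z$, put:
\[
K_a(x)=\bigcap_{m(p)\ge a}\ker x_p .
\]
This increasing filtration is zero for $a\le0$ and equal to $V$ for $a\gg0$. Thus $\Lambda^m(\nu)$ is the disjoint union of the locally closed subsets:
\[
\Lambda(\tc)=\{x\in\Lambda^m(\nu)\mid\dim K_a(x)/K_{a-1}(x)=\tc_a\text{ for all }a\}.
\]
Let $\mathcal C^m_\nu$ be the set of types such that $\Lambda(\tc)\ne\varnothing$, and let $Z_\tc$ be the closure of $\Lambda(\tc)$. For $\lambda\in\N^I$, we say that $x$ is \emph{$\lambda$-stable} if there is an $I$-graded map $f:V\to\C^\lambda$ whose kernel contains no nonzero $x$-stable graded subspace.
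\end{notations}

Our second result is also proved in section~\ref{secproofs}. The Lagrangian property in (1) is known from~\cite{Bo2,BSV}.

\begin{theorem}\label{thmB}
Let $Q$ be any quiver and $m$ a weighting with values in $\{0,1\}$.
\begin{enumerate}
\item The variety $\Lambda^m(\nu)$ is Lagrangian, and $\tc\mapsto Z_\tc$ is a bijection from $\mathcal C^m_\nu$ to $\Irr\Lambda^m(\nu)$.
\item For $\tc\in\mathcal C^m_\nu$, exactly one simple constituent $\F_\tc$ of $L_\tc$ has $Z_\tc$ in its singular support, and:
\[
\CC(\F_\tc)\in[Z_\tc]+\sum_{\tc'\succ\tc}\N\,[Z_{\tc'}].
\]
Every simple $G$-equivariant perverse sheaf with singular support in $\Lambda^m(\nu)$ is isomorphic to exactly one $\F_\tc$.
\item For every $\lambda\in\N^I$, the variety $\Ss(\F_\tc)$ contains a $\lambda$-stable point if and only if $Z_\tc$ does.
\end{enumerate}
\end{theorem}

\begin{example}\label{example}
Let $m$ be the indicator function of $\Omega$. If $Q$ has one vertex, $\mathcal C^m_\nu$ is the set of partitions of $\nu$ for one loop, and the set of compositions for several loops~\cite[\S1]{Bo2}. If every oriented cycle of $Q$ is a product of loops, $m$ is restricted. Otherwise the two kinds of flags may give different varieties. For the oriented cycle of length $2$ and $\nu=(1,1)$, there are three components, of types $(e_1,e_2)$, $(e_2,e_1)$ and $(e_1+e_2)$, and restricted flags only give the first two.
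\end{example}

\section{Nakajima quiver varieties}

From now on $m$ is an arbitrary weighting. Fix an $I$-graded space $W$ of dimension $\lambda$. With $\Hom$ standing for $I$-graded maps, set:
\[
R=E\oplus\Hom(V,W),\qquad X=T^*R=\bar E\oplus\Hom(V,W)\oplus\Hom(W,V).
\]
We write $v=(x,f,g)$ for the points of $X$ and $\omega$ for its symplectic form. The moment map is $\mu(v)=gf+\mu(x)$. It satisfies $\Tr(a\,d\mu_v(u))=\pm\omega(a\cdot v,u)$ for $a\in\mathfrak g$ and $u\in X$.

A point $v\in X$ is \emph{stable} if $\bigcap_p\ker(fx_p)=0$. The group $G$ acts freely on the open set $X^{\rm st}$ of stable points. Recall that:
\[
\M=(\mu^{-1}(0)\cap X^{\rm st})/G
\]
is smooth and symplectic, and that it is projective over $\M_0=\mu^{-1}(0)/\!\!/G$. The $V_i$ induce the tautological bundles on $\M$.

The torus $S=\C^*$ acts on $X$, $\M$ and $\M_0$ by:
\[
t\diamond(x,f,g)=\big((t^{m_h}x_h)_h,f,tg\big).
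\]
This action multiplies $\omega$ and $\mu$ by $t$. A polynomial $\varphi$ on $X$ has \emph{$m$-weight} $k$ if $\varphi(t\diamond v)=t^k\varphi(v)$.

\begin{definition}
Let $N^m\subseteq\mu^{-1}(0)\subseteq X$ be the closed subset on which all the $G$-invariant polynomials of positive $m$-weight vanish. Let $\mathcal S^m(\nu,\lambda)$ be the set of simple $G$-equivariant perverse sheaves on $R$ whose singular support lies in $N^m$ and meets $X^{\rm st}$. We denote by $\CCs$ the part of the characteristic cycle formed by the components which meet $X^{\rm st}$.
\end{definition}

\subsection{Fixed points}

\begin{notations}
Given a type $\tc$, let $\gamma_\tc(t)\in G$ act by $t^{k-1}$ on $V^k$, and put $t*v=\gamma_\tc(t)\cdot(t\diamond v)$. Let $X=\bigoplus_kX_\tc^k$ be the weight decomposition for this action, and $v^0$ the component of $v$ in $X^0_\tc$. The block $V^a\to V^b$ of $x_h$ has weight $m_h+b-a$, the block $V^a\to W$ of $f$ has weight $1-a$, and the block $W\to V^b$ of $g$ has weight $b$. Therefore:
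\[
X_\tc^{\le0}=\{(x,f,g)\mid x\in\bar E_\tc,\ f(V^{\le0})=0,\ g(W)\subseteq V^{\le0}\}.
\]
This subspace is $P_\tc$-stable. It is Lagrangian because $\omega$ pairs $X^k_\tc$ with $X^{1-k}_\tc$. Let $\mathfrak g^j\subseteq\mathfrak g$ be the space of endomorphisms of degree $j$. We have $\operatorname{Lie}P_\tc=\mathfrak g^{\le0}$, $\mathfrak g^j\cdot X^k_\tc\subseteq X_\tc^{j+k}$ and $\mu(X^{\le0}_\tc)\subseteq\mathfrak g^{<0}$.

Let $\M_\tc$ be the image in $\M$ of $X^0_\tc\cap\mu^{-1}(0)\cap X^{\rm st}$, and let $\mathcal C^m(\nu,\lambda)$ be the set of types such that $\M_\tc\neq\varnothing$.
\end{notations}

\begin{proposition}\label{connected}
The $\M_\tc$, for $\tc\in\mathcal C^m(\nu,\lambda)$, are the connected components of $\M^S$.
\end{proposition}

\begin{proof}
If $[v]$ is fixed, the freeness of the action of $G$ gives a unique cocharacter $\gamma$ such that $\gamma(t)\cdot(t\diamond v)=v$. It is conjugate to a unique $\gamma_\tc$. The type $\tc$ records the characters of $S$ on the fibers of the tautological bundles, so it is locally constant. Hence the $\M_\tc$ form a partition of $\M^S$ into open and closed subsets.

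By~\cite[Theorem 1.2 and Corollary 1.5]{MN}, the map $H^*_{G\times S}(\mathrm{pt})\to H^*_S(\M)$ is surjective. Take rational coefficients and write $H^*_S(\mathrm{pt})=\Q[u]$. By the localization theorem, the map
\[
H^*_{G\times S}(\mathrm{pt})[u^{-1}]\to H^*(\M^S)[u^{\pm1}]
\]
is surjective too. Its composition with the restriction to a point of $\M_\tc$ is the pullback along $(\gamma_\tc,\id):S\to G\times S$, which depends only on $\tc$. So every class in $H^0(\M^S)$ is constant on $\M_\tc$.
\end{proof}

\subsection{A Lagrangian subvariety}

Put:
\[
N^\circ_\tc=\{v\in X_\tc^{\le0}\mid\mu(v)=0,\ v^0\text{ stable}\},\qquad N_\tc=G\cdot N^\circ_\tc .
\]
The set $N_\tc^\circ$ is $P_\tc$-stable. For $v\in X^{\le0}_\tc$ we have $v^0=\lim_{t\to\infty}t*v$. It follows that $N_\tc\subseteq X^{\rm st}$, that $N_\tc\ne\varnothing$ if and only if $\tc\in\mathcal C^m(\nu,\lambda)$, and that:
\begin{equation}\label{inN}
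G\cdot\big(X_\tc^{\le0}\cap\mu^{-1}(0)\big)\subseteq N^m .
\end{equation}

\begin{lemma}\label{flag}
For $v\in X$, set $K_a(v)=\bigcap_{m(p)\ge a}\ker(fx_p)$. If $v\in X^{\le0}_\tc$, then $V^{\le a}\subseteq K_a(v)$ for all $a$, with equality if $v^0$ is stable.
\end{lemma}

\begin{proof}
If $m(p)\ge a$, then $x_p(V^{\le a})\subseteq V^{\le0}\subseteq\ker f$. This gives the inclusion. Assume that $v^0=(x^0,f^0,g^0)$ is stable, and let $w\in V$ have its highest nonzero component $w^b$ in degree $b>a$. There is a path $p$ such that $f^0x^0_pw^b\ne0$. As $f^0$ vanishes on $V^k$ for $k\neq1$, we have $m(p)=b-1\ge a$. The vector $x_pw$ lies in $V^{\le1}$ and its component of degree $1$ is $x_p^0w^b$. Hence $fx_pw=f^0x^0_pw^b\neq0$, and $w\notin K_a(v)$.
\end{proof}

\begin{lemma}\label{infinitesimal}
If $v\in N^\circ_\tc$ and $a\in\mathfrak g$ satisfy $a\cdot v\in X_\tc^{\le0}$, then $a\in\mathfrak g^{\le0}$.
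\end{lemma}

\begin{proof}
Otherwise, let $a^j$, with $j>0$, be the highest nonzero component of $a$. The component of weight $j$ of $a\cdot v$ is $a^j\cdot v^0$. It is nonzero because $v^0$ has trivial stabilizer, a contradiction.
\end{proof}

\begin{proposition}\label{strata}
The set $N^m\cap X^{\rm st}$ is the disjoint union of the $N_\tc$, for $\tc\in\mathcal C^m(\nu,\lambda)$. For each such $\tc$, the variety $G\times^{P_\tc}N^\circ_\tc$ is smooth and connected of dimension $\dim R$, and its map to $X$ is an injective isotropic immersion with image $N_\tc$.

In particular, the closures $\overline{N_\tc}$ are pairwise distinct and Lagrangian, and they are the irreducible components of $N^m$ which meet $X^{\rm st}$.
\end{proposition}

\begin{proof}
Let $v\in N^m$ be stable. The image of $t\diamond[v]$ in $\M_0$ has a limit as $t\to\infty$, and so does $t\diamond[v]$ by properness. We get an $S$-equivariant map from the affine line $\C^*\cup\{\infty\}$ to $\M$. The pullbacks of the tautological bundles have homogeneous bases, since finitely generated graded projective $\C[t^{-1}]$-modules are graded free. Such bases give a lift $t\mapsto v(t)\in\mu^{-1}(0)\cap X^{\rm st}$ of this map, and a cocharacter $\gamma$ such that $v(t)=\gamma(t)\cdot(t\diamond v(1))$ for $t\in\C^*$. After conjugation, $\gamma=\gamma_\tc$ for some $\tc$. Then $v(1)\in N^\circ_\tc$, and $v\in N_\tc$. The union is disjoint because, by~\ref{flag}, the dimensions of the $K_a(v)$ determine $\tc$.

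Let $v\in N_\tc^\circ$. The trace identifies the dual of $\mathfrak g^{<0}$ with $\mathfrak g^{>0}$. If $a\in\mathfrak g^{>0}$ annihilates $d\mu_v(X_\tc^{\le0})$, then $a\cdot v$ is orthogonal to the Lagrangian subspace $X_\tc^{\le0}$, hence belongs to it, and $a=0$ by~\ref{infinitesimal}. So $\mu:X_\tc^{\le0}\to\mathfrak g^{<0}$ is a submersion at $v$. Thus $N^\circ_\tc$ is smooth of dimension $\dim R-\dim G/P_\tc$, and:
\begin{equation}\label{tangent}
T_vN^\circ_\tc=X_\tc^{\le0}\cap\ker d\mu_v .
\end{equation}
The action $*$ joins $v$ to $v^0$ inside $N^\circ_\tc$. Moreover $N_\tc^\circ\cap X^0_\tc$ is a principal bundle over $\M_\tc$ under the centralizer of $\gamma_\tc$, which is connected. Hence $N^\circ_\tc$ is connected by~\ref{connected}.

The map $G\times^{P_\tc}N^\circ_\tc\to X$ is injective by~\ref{flag}, and it is an immersion by~\ref{infinitesimal}. The image of its differential at $v$ is $\mathfrak g\cdot v+T_vN_\tc^\circ$. Both summands lie in $\ker d\mu_v=(\mathfrak g\cdot v)^\perp$ and the second one is isotropic, so the sum is isotropic.
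\end{proof}

\subsection{Lusztig sheaves}

Put $R_\tc=R\cap X_\tc^{\le0}$. The action $*$ preserves $R$ and $R^*$, so the Lagrangian subspace $X_\tc^{\le0}$ is equal to $R_\tc\oplus R_\tc^\perp$. Consider the smooth variety:
\[
Y_\tc=G\times^{P_\tc}R_\tc\subseteq R\times G/P_\tc,
\]
its projection $\pi:Y_\tc\to R$, and the semisimple complex $\tilde L_\tc=\pi_*\C$. The conormal bundle of $Y_\tc$ is $G\times^{P_\tc}X_\tc^{\le0}$. It maps to $X$ by the action, and to $T^*(G/P_\tc)=G\times^{P_\tc}\mathfrak g^{<0}$ by $\pm\mu$. The estimate for proper direct images~\cite[5.4.4]{KSc} gives:
\begin{equation}\label{ssbound}
\Ss(\tilde L_\tc)\subseteq G\cdot\big(X_\tc^{\le0}\cap\mu^{-1}(0)\big).
\end{equation}

We will use the description of characteristic cycles by vanishing cycles (see~\cite{Gi} and~\cite[Chapter IX]{KSc}). Let $\F$ be perverse on $R$, and let $\psi$ be holomorphic near $r$ with $\psi(r)=0$. Assume that $d\psi(r)$ either lies outside $\Ss(\F)$, or is a smooth point of $\Ss(\F)$ at which the graph of $d\psi$ is transversal to $\Ss(\F)$. Then the stalk $(\phi_\psi\F)_r$ is zero in the first case. In the second case, its total dimension is the multiplicity in $\CC(\F)$ of the component through $d\psi(r)$.

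\begin{proposition}\label{triangular}
Let $\tc\in\mathcal C^m(\nu,\lambda)$. Exactly one simple constituent $\tilde\F_\tc$ of $\tilde L_\tc$ has $\overline{N_\tc}$ in its singular support. It belongs to $\mathcal S^m(\nu,\lambda)$, and:
\[
\CCs(\tilde\F_\tc)\in[\overline{N_\tc}]+\sum_{\tc'\succ\tc}\N\,[\overline{N_{\tc'}}].
\]
\end{proposition}

\begin{proof}
By~\eqref{inN} and~\eqref{ssbound}, we have $\Ss(\tilde L_\tc)\subseteq N^m$. By~\eqref{ssbound} and~\ref{flag}, $\Ss(\tilde L_\tc)$ can meet $N_{\tc'}$ only if $\tc\preceq\tc'$. It remains to prove that the multiplicities of $\overline{N_\tc}$ in the characteristic cycles of the simple constituents of $\tilde L_\tc$ add up to $1$.

Choose $v=(r,\xi)\in N^\circ_\tc$ at which $N^m$ is smooth. Choose a polynomial $\psi$ of degree at most $2$ on $R$, with $\psi(r)=0$, such that the graph $\Gamma$ of $d\psi$ meets $\overline{N_\tc}$ transversally at $v$. We have to show that
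\[
(\phi_\psi\tilde L_\tc)_r=R\Gamma\big(\pi^{-1}(r),\phi_{\psi\circ\pi}\C\big)
\]
has total dimension $1$. This holds if $\psi\circ\pi$ has exactly one critical point lying in $\pi^{-1}(r)$, and if this point is nondegenerate.

The critical points of $\psi\circ\pi$ correspond to the points where the conormal bundle of $Y_\tc$ meets the product of $\Gamma$ with the zero section of $T^*(G/P_\tc)$. The nondegenerate ones correspond to the transversal intersections. Thus a point $(r,\mathsf gP_\tc)$ is critical if and only if $\mathsf g^{-1}v\in X^{\le0}_\tc$. By~\ref{flag}, this implies $\mathsf gV^{\le a}\subseteq K_a(v)=V^{\le a}$ for all $a$, so it holds exactly when $\mathsf g\in P_\tc$.

At this point, consider a vector tangent to both submanifolds. Its image in $T^*(G/P_\tc)$ is tangent to the zero section, so it is tangent to $G\times^{P_\tc}N_\tc^\circ$ by~\eqref{tangent}. Its image in $X$ is then tangent to both $\overline{N_\tc}$ and $\Gamma$, hence is zero. The vector itself is zero because the map of~\ref{strata} is an immersion.
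\end{proof}

\section{Traces}

We are going to enlarge $N^m$ to a variety $N^{m'}$ which is defined by a Hamiltonian action, and for which simple sheaves can be counted.

\subsection{A Hamiltonian action}

Let $T=\C^*$ act on $X$ by:
\[
z\cdot(x,f,g)=\big((z^{2m_h-1}x_h)_h,f,g\big).
\]
This is the cotangent lift of a linear action on $R$, and it commutes with $G$ and $S$. A polynomial has \emph{$T$-weight} $\tau$ if $\varphi(z\cdot v)=z^\tau\varphi(v)$.

Fix nonconstant generators $\varphi_1,\dots,\varphi_d$ of $\C[X]^G$, homogeneous with respect to each of the variables $x_h$, $f$ and $g$. Let $\ell_j>0$ be the degree of $\varphi_j$, $k_j$ its $m$-weight and $\tau_j$ its $T$-weight. Invariance under the scalars of $G$ shows that $\varphi_j$ has the same degree in $f$ and in $g$. Hence:
\begin{equation}\label{weights}
\tau_j=2k_j-\ell_j,\qquad\text{and so}\qquad\tau_j\ge0\ \Rightarrow\ k_j>0 .
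\end{equation}
If $Y$ is a smooth variety with connected components $Y_\alpha$, we put:
\[
b_{\rm mid}(Y)=\sum_\alpha\dim H^{\dim_\C Y_\alpha}(Y_\alpha,\C).
\]

\begin{lemma}\label{mprime}
For every large enough integer $b$, the weighting $m'=m+b(2m-1)$ satisfies:
\begin{enumerate}
\item $N^m\subseteq N^{m'}=\{v\in\mu^{-1}(0)\mid\varphi_j(v)=0\text{ whenever }\tau_j\ge0\}$;
\item $|\mathcal C^{m'}(\nu,\lambda)|=b_{\rm mid}(\M^T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $m'$-weight of $\varphi_j$ is $k_j+b\tau_j$. For $b\gg0$, it is positive exactly when $\tau_j\ge0$, by~\eqref{weights}. A monomial of positive weight in the $\varphi_j$ has a factor of positive weight. This gives the equality in (1), and the inclusion follows from~\eqref{weights}.

The action attached to $m'$ is that of the subgroup $\{(t,t^b)\}$ of $S\times T$. Only finitely many subgroups of $S\times T$ occur as stabilizers of points of $\M$, so for $b\gg0$ this subgroup has the same fixed points as $S\times T$. By~\ref{connected} applied to $m'$, the number of components of $\M^{S\times T}$ is $|\mathcal C^{m'}(\nu,\lambda)|$.

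Let $Y$ be a component of $\M^T$. It is $S$-stable and symplectic, say of dimension $2e$. The $\varphi_j$ which do not vanish on $Y$ have $\tau_j=0$, hence $k_j>0$. So $S$ contracts the image of $Y$ in $\M_0$ to a point as $t\to0$. By properness, every point of $Y$ has a limit as $t\to0$, and $Y^S$ is projective. For such a variety the Bia\l ynicki-Birula decomposition gives (see~\cite[\S1]{HRV}):
\[
\dim H^{2e}(Y)=\sum_F\dim H^{2e-2n_F}(F).
\]
Here $F$ runs over the components of $Y^S$, and $n_F$ is the number of negative weights of $TY$ along $F$. The symplectic form pairs the weights $k$ and $1-k$, so $n_F+\dim F=e$. Each term of the sum is therefore equal to $1$, which proves (2).
\end{proof}

We fix such an $m'$. The rest of this section proves the following:

\begin{theorem}\label{bound}
We have $|\mathcal S^{m'}(\nu,\lambda)|\le b_{\rm mid}(\M^T)$.
\end{theorem}

\subsection{Highest weight spaces}

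Let $D$ be the algebra of polynomial differential operators on $R$. For $a\in\mathfrak g$, let $\hat a\in D$ be the vector field by which $a$ acts on $\C[R]$; its symbol is $\Tr(a\mu)$. Let $\mathsf e\in D^G$ be the vector field such that $\mathsf e(\varphi)=\tau\varphi$ when $\varphi\in\C[R]$ has $T$-weight $\tau$. The eigenspaces of $[\mathsf e,-]$ define a grading $D=\bigoplus_kD_k$, which induces the grading by $T$-weight on symbols.

By the Riemann--Hilbert correspondence, each $\F\in\mathcal S^{m'}(\nu,\lambda)$ corresponds to a simple regular holonomic $D$-module $M$ with characteristic variety $\Ss(\F)$. This module has a compatible rational action of $G$, whose differential is given by the operators $\hat a$. For any rational $G$-module $M$, let $M^{(n)}$ be the subspace on which $G$ acts by the character $\prod_i\det_{V_i}^n$.

\begin{lemma}\label{euler}
The operator $\mathsf e$ is diagonalizable on $M$, with eigenvalues in a single coset of $\Z$.
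\end{lemma}

\begin{proof}
The symbol of $\mathsf e$ is $\sum_{h\in\Omega}(2m_h-1)\Tr(x_{\bar h}x_h)$. It is invariant of $m'$-weight $1$, so it vanishes on $\Ss(\F)$. If $\alpha:T\times R\to R$ is the action, it follows that the covectors in $\Ss(\alpha^*\F)$ have no component along $T$. By~\cite[5.4.5]{KSc}, $\alpha^*\F$ is then isomorphic to $\C\boxtimes\F$ over every disc of $T$. As $\F$ is simple, these isomorphisms are unique up to scalars. Hence $\alpha^*\F\simeq\mathcal L\boxtimes\F$ for a local system $\mathcal L$ of rank one.

Since $M$ is regular, we get $\alpha^*M\simeq z^\kappa\C[z^{\pm1}]\boxtimes M$ for some $\kappa\in\C$. The vector field $z\partial_z-\mathsf e$ is tangent to the fibers of $\alpha$, so it kills the pullback of any element of $M$. Writing a nonzero such pullback as $\sum_kz^{\kappa+k}\otimes u_k$, we find $\mathsf eu_k=(\kappa+k)u_k$. Thus $\mathsf e$ has an eigenvector $u$, and $M=\sum_kD_ku$ by simplicity.
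\end{proof}

\begin{lemma}\label{finite}
For $n\gg0$, the space $M^{(n)}$ is nonzero. The eigenspaces of $\mathsf e$ on $M^{(n)}$ are finite dimensional, and the real parts of the eigenvalues are bounded above.
\end{lemma}

\begin{proof}
Choose a $G$-stable good filtration of $M$, for the order filtration of $D$. Then $\gr M$ is a finitely generated equivariant $\C[X]$-module with support $\Ss(\F)$, and $\gr(M^{(n)})=(\gr M)^{(n)}$.

Let $v$ be a stable point of the support. For each $i$, some $\nu_i\times\nu_i$ minor of the map $(fx_p)_p$ restricted to $V_i$ does not vanish at $v$. The product $\sigma$ of these minors lies in $\C[X]^{(1)}$. All the points of the affine open set $\{\sigma\neq0\}$ are stable, so the orbit $Gv\simeq G$ is closed in it. The restriction of $\gr M$ to this orbit has a nonzero invariant section. By reductivity, it lifts to an invariant element $w\neq 0$ of $(\gr M)[\sigma^{-1}]$. For $n\gg0$ the element $\sigma^nw$ comes from $\gr M$, so $(\gr M)^{(n)}\ne0$.

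The $\C[X]^G$-module $(\gr M)^{(n)}$ is finitely generated. By~\ref{mprime} (1), the $\varphi_j$ with $\tau_j\ge0$ act nilpotently on it. So it is finitely generated over the algebra generated by the $\varphi_j$ with $\tau_j<0$. Lift these to operators $\hat\varphi_j\in D^G_{\tau_j}$. By induction on the filtration degree, $M^{(n)}$ is spanned by the monomials in the $\hat\varphi_j$ applied to finitely many vectors. By~\ref{euler}, we may take these vectors to be eigenvectors of $\mathsf e$. Each $\hat\varphi_j$ lowers eigenvalues by at least $1$, and the lemma follows.
\end{proof}

For $n\gg0$, let $U_n(M)$ be the eigenspace of the highest eigenvalue of $\mathsf e$ on $M^{(n)}$. It is a nonzero finite dimensional $D_0^G$-module. It is killed by $D^G_k$ for $k>0$, and by $\hat a-n\Tr(a)$ for $a\in\mathfrak g$.

\begin{lemma}\label{simple}
The $D^G_0$-module $U_n(M)$ is simple. If $U_n(M)\simeq U_n(M')$, then $M\simeq M'$.
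\end{lemma}

\begin{proof}
Take $u,u'\in U_n(M)$ with $u\ne0$. Then $u'=\delta u$ for some $\delta\in D$. The vectors $u$ and $u'$ have the same weights for $G$ and for $\mathsf e$, so we may replace $\delta$ by its projection to $D_0^G$. This proves simplicity.

Let $\iota:U_n(M)\to U_n(M')$ be an isomorphism. Since $\mathsf e\in D^G_0$, the two highest eigenvalues agree. By the same projection argument, the submodule $D\cdot(u,\iota u)$ of $M\oplus M'$ meets $U_n(M)\oplus U_n(M')$ in $D^G_0\cdot(u,\iota u)$, which is the graph of $\iota$. So this submodule is proper, hence simple. It surjects onto both $M$ and $M'$.
\end{proof}

\subsection{Poisson traces}

\begin{notations}
Let $\mathbf D$ be the homogenized Weyl algebra of $R$. It is generated over $\C[\hbar]$ by linear coordinates $r_\alpha$ on $R$ and the dual coordinates $\xi_\alpha$, with $[\xi_\alpha,r_\beta]=\delta_{\alpha\beta}\hbar$ and the other commutators equal to zero. We view $\hat a$ in $\mathbf D$ by writing $\xi_\alpha$ for $\partial/\partial r_\alpha$. Add a central variable $s$. The algebra $\mathbf D[s]$ is graded by $\deg r_\alpha=\deg\xi_\alpha=1$ and $\deg\hbar=\deg s=2$. It is also graded by $T$-weight, and lower indices refer to this second grading. Put:
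\begin{gather*}
A=\mathbf D[s]^G,\qquad J=\Big(\sum_{a\in\mathfrak g}\mathbf D[s]\,(\hat a-s\Tr a)\Big)^G,\\
\mathbf H=A_0\Big/\Big(J_0+\sum_{k>0}A_{-k}A_k+\hbar^{-1}[A_0,A_0]\Big),
\end{gather*}
where $[A_0,A_0]$ is the linear span of the commutators. This is a nonnegatively graded $\C[\hbar,s]$-module. We denote by $\mathbf H(\eta,\zeta)$ its fiber at $\hbar=\eta$, $s=\zeta$.
\end{notations}

We first describe the fibers at $\hbar=0$. Let $B=\C[\mu^{-1}(\zeta\id)]^G$, where the fiber of $\mu$ is taken as a scheme. This is a Poisson algebra, and so is
\[
C^\zeta=B_0\Big/\sum_{k>0}B_{-k}B_k=B/(B_k,\ k\ne0),
\]
which is the algebra of functions on the fixed point scheme $(\Spec B)^T$. Since taking $G\times T$-invariants is exact, we have:
\begin{equation}\label{classical}
\mathbf H(0,\zeta)=C^\zeta/\{C^\zeta,C^\zeta\}.
\end{equation}

\begin{lemma}\label{fg}
The $\C[\hbar,s]$-module $\mathbf H$ is finitely generated.
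\end{lemma}

\begin{proof}
By the graded Nakayama lemma and~\eqref{classical}, it suffices to show that $C/\{C,C\}$ is finite dimensional for $C=C^0$. We follow the method of~\cite{ES1}.

The variety $\M_0$ is a finite union of symplectic leaves $\Sigma$. These are smooth locally closed subvarieties whose tangent spaces are spanned by the Hamiltonian vector fields (see~\cite{BS}; the framing is removed as in~\cite[\S1]{CB}). As $T$ is connected, each leaf is $T$-stable, and $\Sigma^T$ is smooth. For $y\in\Sigma^T$, the map $B\to T_y\Sigma$ sending a function to its Hamiltonian vector is surjective and $T$-equivariant. So it maps $B_0$ onto $T_y(\Sigma^T)$.

Write $C=\C[\mathbb A]/\mathfrak a$ for an affine space $\mathbb A$. For $\varphi\in C$, lift the derivation $\{\varphi,-\}$ to a vector field $\theta_\varphi$ on $\mathbb A$. Consider the right $D_{\mathbb A}$-module:
\[
\mathcal M=D_{\mathbb A}\Big/\Big(\mathfrak aD_{\mathbb A}+\sum_\varphi\theta_\varphi D_{\mathbb A}\Big).
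\]
By the previous paragraph, its characteristic variety lies in the finite union of the conormal bundles of the $\Sigma^T$. Hence $\mathcal M$ is holonomic, and its direct image to a point has finite dimensional cohomology. In degree zero this cohomology is $\mathcal M\otimes_{D_{\mathbb A}}\C[\mathbb A]=C/\{C,C\}$.
\end{proof}

\begin{lemma}\label{generic}
We have $\dim\mathbf H(0,1)=b_{\rm mid}(\M^T)$.
\end{lemma}

\begin{proof}
If $\mu(v)=\id$ and $V'\subseteq\ker f$ is graded and $x$-stable, then $\sum_i\dim V'_i=\Tr(\mu(v)|_{V'})=0$. So all the points of $\mu^{-1}(\id)$ are stable, and $\M_1=\mu^{-1}(\id)/G$ is a smooth affine symplectic scheme. The same is true of $\Spec C^1=\M_1^T$. The bracket of $C^1$ is the one given by the restricted symplectic form, because the Hamiltonian vector fields of $T$-invariant functions are tangent to $\M_1^T$.

Let $Y$ be a component of $\M^T_1$, of dimension $2e$. If $e>0$, the form $\{\varphi,\varphi'\}\,\omega^e$ is a fixed nonzero multiple of $d(\varphi\,d\varphi'\wedge\omega^{e-1})$, and the forms $\varphi\,d\varphi'\wedge\omega^{e-1}$ span $\Omega^{2e-1}(Y)$. Hence:
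\[
\C[Y]/\{\C[Y],\C[Y]\}\simeq\Omega^{2e}(Y)/d\Omega^{2e-1}(Y)=H^{2e}(Y,\C).
\]
This is also true for $e=0$. By~\eqref{classical}, we get $\dim\mathbf H(0,1)=b_{\rm mid}(\M_1^T)$.

By the Kempf--Ness theorem, $\M$ and $\M_1$ are hyperk\"ahler quotients of the quaternionic vector space $X$ by the maximal compact subgroup of $G$, as in~\cite[\S\S3--4]{Na}. For $\M$, the real moment map is a nonzero multiple of the identity and the complex one is zero. For $\M_1$ it is the other way round. Multiplication by a suitable nonzero quaternion carries one level set onto the other. It commutes with the unitary group of $R$, hence with the circle in $T$. So $\M^T$ and $\M^T_1$ are diffeomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound}]
Take $l$ distinct elements of $\mathcal S^{m'}(\nu,\lambda)$, with $D$-modules $M_1,\dots,M_l$. By~\ref{simple}, for $n\gg0$ the $U_n(M_j)$ are pairwise nonisomorphic finite dimensional simple $D_0^G$-modules. Their characters are thus linearly independent.

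The specialization of $A_0$ at $(\hbar,s)=(1,n)$ is $D^G_0$. The images of $J_0$ and of $A_{-k}A_k$, for $k>0$, act by zero on $U_n(M_j)$, and characters vanish on commutators. So the characters factor through $\mathbf H(1,n)$, and $l\le\dim\mathbf H(1,n)$ for all $n\gg0$.

Since $\mathbf H$ is graded, $\mathbf H(1,n)\simeq\mathbf H(1/n,1)$. By~\ref{fg}, the $\C[\hbar]$-module $\mathbf H/(s-1)\mathbf H$ is finitely generated. All but finitely many of its fibers have dimension equal to its rank, which is at most $\dim\mathbf H(0,1)$. We conclude by~\ref{generic}.
\end{proof}

\section{Simple perverse sheaves}\label{secproofs}

\subsection{The framed case}

\begin{theorem}\label{framed}
For every weighting $m$ and all $\nu,\lambda\in\N^I$, the map $\tc\mapsto\tilde\F_\tc$ is a bijection from $\mathcal C^m(\nu,\lambda)$ to $\mathcal S^m(\nu,\lambda)$. The cycles $\CCs(\tilde\F_\tc)$ form a basis of the lattice spanned by the $[\overline{N_\tc}]$.
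\end{theorem}

\begin{proof}
For any weighting, the injectivity and the second assertion follow from~\ref{triangular}. For the weighting $m'$, \ref{mprime} (2) and~\ref{bound} give $|\mathcal S^{m'}(\nu,\lambda)|\le|\mathcal C^{m'}(\nu,\lambda)|$. So the map is bijective for $m'$, and the cycles $\CCs(\F)$, for $\F\in\mathcal S^{m'}(\nu,\lambda)$, are linearly independent.

Now let $\F\in\mathcal S^m(\nu,\lambda)$. By~\ref{strata}, $\CCs(\F)$ is a combination of the $[\overline{N_\tc}]$ with $\tc\in\mathcal C^m(\nu,\lambda)$, hence of the corresponding $\CCs(\tilde\F_\tc)$. By~\ref{mprime} (1), $\F$ and these $\tilde\F_\tc$ all belong to $\mathcal S^{m'}(\nu,\lambda)$. Linear independence forces $\F$ to be one of the $\tilde\F_\tc$.
\end{proof}

\subsection{The unframed case}

Let $q:R\to E$ be the projection, and put $q^\dagger=q^*[\dim\Hom(V,W)]$. This functor is fully faithful on perverse sheaves and preserves simplicity. Moreover:
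\begin{equation}\label{pullback}
\CC(q^\dagger\F)=\CC(\F)\times\Hom(V,W)\times\{0\}.
\end{equation}
Shifting the indices of a type does not change $G\cdot\bar E_\tc$, and after such a shift $V^{\le0}=0$. Hence~\eqref{inN} gives:
\begin{equation}\label{LinN}
\Lambda^m(\nu)\times\Hom(V,W)\times\{0\}\subseteq N^m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The inclusion $\Ss(L_\tc)\subseteq\Lambda^m(\nu)$ is~\eqref{ssbound} for $W=0$.

Conversely, let $\F$ be simple and equivariant with $\Ss(\F)\subseteq\Lambda^m(\nu)$. Take $\lambda=\nu$. A point $(x,f,0)$ with $f$ invertible is stable. So every component of~\eqref{pullback} meets $X^{\rm st}$, and $q^\dagger\F\in\mathcal S^m(\nu,\nu)$ by~\eqref{LinN}. By~\ref{framed}, a shift of $q^\dagger\F$ is a direct summand of some $\tilde L_\tc$. The restriction of $\tilde L_\tc$ to $E\times\{0\}$ is $L_\tc$, by proper base change. Hence a shift of $\F$ is a direct summand of $L_\tc$. The linear independence follows from~\eqref{pullback} and~\ref{framed}.
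\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\lambda$ be arbitrary and let $v=(x,f,g)$ be stable. We claim that $K_a(v)=\bigcap_{m(p)\ge a}\ker x_p$. Indeed, if $w\in K_a(v)$ and $m(p)\ge a$, then $fx_{p'}x_pw=0$ for every path $p'$, since $m\ge0$. So $x_pw=0$ by stability. The other inclusion is clear.

If $v\in N^\circ_\tc$, the claim and~\ref{flag} give $V^{\le0}=0$, hence $g=0$ and $x\in\Lambda(\tc)$. Together with~\eqref{LinN} and~\ref{strata}, this shows that for every type:
\begin{equation}\label{product}
N_\tc=\big(\Lambda(\tc)\times\Hom(V,W)\times\{0\}\big)\cap X^{\rm st}.
\end{equation}

Take $\lambda=\nu$. Then $\mathcal C^m(\nu,\nu)=\mathcal C^m_\nu$, and the open subset of $N_\tc$ where $f$ is invertible is isomorphic to $\Lambda(\tc)\times G$. By~\ref{strata}, each nonempty $\Lambda(\tc)$ is thus irreducible and isotropic of dimension $\dim E$. This proves (1).

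For any $\lambda$, \eqref{product} now shows that $\mathcal C^m(\nu,\lambda)$ is the set of $\tc\in\mathcal C^m_\nu$ such that $Z_\tc$ contains a $\lambda$-stable point, as $\lambda$-stability is an open condition. For such a type we have:
\[
\overline{N_\tc}=Z_\tc\times\Hom(V,W)\times\{0\},\qquad R_\tc=E_\tc\oplus\Hom(V,W),\qquad\tilde L_\tc=q^*L_\tc .
\]
For $\lambda=\nu$, assertion (2) is then the translation of~\ref{triangular} and~\ref{framed} through~\eqref{pullback} and~\eqref{LinN}. We also get $\tilde\F_\tc=q^\dagger\F_\tc$ for every $\lambda$ and every $\tc\in\mathcal C^m(\nu,\lambda)$.

Finally, assume that $\Ss(\F_\tc)$ contains a $\lambda$-stable point. Then $q^\dagger\F_\tc\in\mathcal S^m(\nu,\lambda)$. By~\ref{framed}, $q^\dagger\F_\tc\simeq q^\dagger\F_{\tc'}$ for some $\tc'\in\mathcal C^m(\nu,\lambda)$. Hence $\tc=\tc'$, and $Z_\tc$ contains a $\lambda$-stable point. The converse holds because $Z_\tc\subseteq\Ss(\F_\tc)$. This proves (3).
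\end{proof}

\subsection{Canonical bases and crystals}

Let $m$ take its values in $\{0,1\}$. Denote by $\mathcal A(\nu)$ the abelian category of all $G$-equivariant perverse sheaves on $E$ with singular support in $\Lambda^m(\nu)$. Denote by $\mathcal A(\nu,\lambda)$ its quotient by the Serre subcategory of objects whose singular support has no $\lambda$-stable point. Let $\mathfrak L^m(\nu,\lambda)\subseteq\M$ be the variety of classes of stable points $(x,f,0)$ with $x\in\Lambda^m(\nu)$.

\begin{corollary}
The characteristic cycle induces isomorphisms:
\[
K_0(\mathcal A(\nu))\simeq\Z[\Irr\Lambda^m(\nu)],\qquad K_0(\mathcal A(\nu,\lambda))\simeq\Z[\Irr\mathfrak L^m(\nu,\lambda)].
\]
The map $\F_\tc\mapsto Z_\tc$ is the only bijection from $\mathcal P^m(\nu)$ to $\Irr\Lambda^m(\nu)$ which sends each sheaf to a component of its singular support.
\end{corollary}

\begin{proof}
By~\ref{thmB}, the simple objects of the two categories are the $\F_\tc$ with $\tc$ in $\mathcal C^m_\nu$ and in $\mathcal C^m(\nu,\lambda)$ respectively, and both maps have unitriangular matrices. A bijection as in the statement gives a permutation $\beta$ of the finite ordered set $\mathcal C^m_\nu$ such that $\beta(\tc)\succeq\tc$ for all $\tc$. Such a permutation is the identity.
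\end{proof}

\begin{remark}
Let $m$ be restricted and equal to $1$ on the loops of $\Omega$. The crystal theory of~\cite{Bo2} proceeds one vertex at a time, and applies to this weighting (compare~\ref{example}). It identifies the sets of components of the varieties $\Lambda^m(\nu)$ and $\mathfrak L^m(\nu,\lambda)$ with $\mathcal B(\infty)$ and $\mathcal B(\lambda)$. These crystals therefore classify all the simple objects of $\bigoplus_\nu\mathcal A(\nu)$ and of $\bigoplus_\nu\mathcal A(\nu,\lambda)$.

Moreover, up to a Fourier transform along the loops, $\mathcal P^m(\nu)$ is the canonical basis of $U^+[\nu]$ constructed in~\cite{Bo1}. So~\ref{thmA} and~\ref{thmB} give back the equality $|\Irr\Lambda^m(\nu)|=\dim U^+[\nu]$, from which the semicanonical basis is deduced in~\cite{Bo2}, without the grand loop argument.
\end{remark}

\end{document}
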